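\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Dfr}{\mathfrak D}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\ol}{\overline}
\newcommand{\adeg}{\widehat{\deg}\,}
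\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Finiteness of Jacobians with almost compact Hodge group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finiteness theorem of Zilber--Pink type for the open Torelli locus. In each genus, only finitely many Jacobians have a Hodge group whose rank is nearly maximal and whose real form is nearly compact, in an explicit numerical sense. For instance, in each genus $g\ge 26$ only finitely many Jacobians are isogenous to the product of an arbitrary elliptic curve and a nondegenerate CM abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the intersection of the open Torelli locus $\Tcal_g^\circ\subset\Acal_g$ with Shimura subvarieties. The basic problem is the following.

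\begin{conjecture}[Coleman, Oort]\label{conj}
For each $g\ge 8$, only finitely many smooth projective complex curves of genus $g$ have a Jacobian of CM type.
\end{conjecture}

By the Andr\'e--Oort theorem \cite{Ts}, this says that no Shimura subvariety of positive dimension lies generically in $\Tcal_g^\circ$. Chen, Lu and Zuo attacked it with slope inequalities for fibred surfaces, according to whether the unitary part of the Higgs bundle is large \cite{CLZ16} or small \cite{CLZ17}. A recent preprint of J.~Chen \cite{Ch} proves it for $g\ge1000$.

The Zilber--Pink conjecture leads one to replace the CM points by the union of infinitely many Shimura subvarieties of positive dimension. By \cite{CLZ16}, a \emph{single} Shimura subvariety with large unitary part contains only finitely many Jacobians. Neither this nor Conjecture~\ref{conj} controls the union, in which the endomorphism algebra and the isogeny degrees are unbounded. We prove finiteness for such unions.

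Let $X$ be a smooth projective complex curve of genus $g$, with Jacobian $J$ and Hodge group $\Hg(J)\subset\mathrm{Sp}_{2g}$. For a complex character $\chi$ of the centre of $\End(J)\otimes\Q$, let $m_\chi$ be its multiplicity in $H^{1,0}(X)$. Put
\[
r(X)=\sum_\chi\min(m_\chi,m_{\bar\chi}),\qquad \delta(X)=g-\rank\Hg(J).
\]
The first invariant measures the non-compactness of $\Hg(J)_\R$. It vanishes exactly for CM Jacobians. It is at most $g$ minus the unitary rank, in the sense of \cite{CLZ17}, of the smallest Shimura subvariety through $J$.

\begin{theorem}\label{main}
For each $g$, there are only finitely many curves $X$ of genus $g$, up to isomorphism, such that
\begin{equation}\label{hyp}
r(X)+\max\{2,\,4\delta(X)\}<\frac{g-1}{6}.
\end{equation}
\end{theorem}

A CM abelian variety $A$ is \emph{nondegenerate} if $\dim\Hg(A)=\dim A$. Examples are those with a Weyl CM field \cite{CO} and the simple ones of prime dimension (Tankeev, Ribet \cite{Ri}).

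\begin{corollary}\label{cor}
For each $g$, only finitely many curves of genus $g$ have a Jacobian $J$ of one of the following kinds:
\begin{itemize}
\item[(i)] $g\ge26$, and $J$ is isogenous to the product of an elliptic curve and a nondegenerate CM abelian variety;
\item[(ii)] $J$ has a nondegenerate CM isogeny factor of codimension $c\ge1$, and $g>30c+1$;
\item[(iii)] $\End(J)\otimes\Q$ contains a CM field $L\ni1$ of degree $2e$, stable under the Rosati involution, with signatures $(p_i,q_i)_{1\le i\le e}$, the group $\Hg(J)$ contains the special unitary group of $H^1(J,\Q)$ over $L$, and $g>12\sum_i\min(p_i,q_i)+24e+1$;
\item[(iv)] $\Hg(J)$ has rank $g$ and real rank less than $(g-13)/12$.
\end{itemize}
\end{corollary}

Here the CM fields, the complementary factors and the degrees of the isogenies all vary freely. The arithmetic input is a height bound, which needs no condition on $\delta$.

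\begin{theorem}\label{height}
A curve $X$ with $6r(X)<g-1$ is defined over $\Qbar$. If it is defined over a number field of degree $D$, then for each $\varepsilon>0$ its stable Faltings height satisfies $h_F(J)\le C(g,\varepsilon)D^\varepsilon$.
\end{theorem}

Finiteness for Weyl CM Jacobians is due to Chai and Oort \cite{CO}, given Andr\'e--Oort. The closest precedents for (i) concern points isogenous to $E\times\mathrm{CM}$ on Hodge generic curves in $\Acal_2$. They were treated by Daw and Orr \cite{DO} under a degeneration hypothesis, and without it in the preprint \cite{OA}. We follow the Pila--Zannier strategy as developed by Habegger--Pila \cite{HP} and Daw--Ren \cite{DR}. Xiao's inequality \cite{Xi}, which also underlies \cite{CLZ16}, supplies the two things this strategy lacks:
\begin{itemize}
\item It makes a certain line bundle big on every subvariety meeting the locus of smooth curves. This bounds heights, in the spirit of \cite{Ha}. The height for that bundle is compared with CM heights through Weil classes, an idea which goes back to \cite{Gr,De}; compare also \cite{PST}.
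\item The same bigness excludes certain analytic arcs of Jacobians. These need not be algebraic, and this allows us to rule out the output of the counting theorem.
\end{itemize}

Theorem~\ref{main} is independent of \cite{Ch}, and our proof is not effective. Because of the condition on $\delta$, it does not settle Conjecture~\ref{conj} for $8\le g<1000$.

Section 2 contains the linear algebra. Section 3 draws the geometric consequences of Xiao's inequality. Section 4 proves Theorem~\ref{height} and then the other results.

\subsection*{Notations}
The letters $C,\kappa$ denote positive constants which depend only on $g$ and may change from line to line; $C_\varepsilon$ may also depend on $\varepsilon$. Adjoints for polarizations are written $u^\dagger$, and adjoints for Hodge metrics $u^*$. These agree for morphisms of Hodge structures. Line bundles are written additively.

\section{Preliminaries on Hodge groups and the Siegel space}

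\subsection{The invariants $r$ and $\delta$}
The commutant of $\Hg(J)$ on $H^1(X,\Q)$ is given by $\End(J)\otimes\Q$. So the eigenspaces of its centre on $H^1(X,\Cbb)$ are the isotypic components for $\Hg(J)_\Cbb$, and the eigenspace of $\chi$ has Hodge numbers $(m_\chi,m_{\bar\chi})$. Hence for every decomposition $H^1(X,\Cbb)=\bigoplus N$ into subrepresentations,
\begin{equation}\label{rmin}
r(X)\le\sum_N\min(\dim N^{1,0},\dim N^{0,1}),
\end{equation}
with equality if the $N$ are irreducible.

Since $\bar\chi=\chi\circ\dagger$, the number $r(X)$ is unchanged when $X$ is conjugated by an automorphism of $\Cbb$. So is $\delta(X)$, because Hodge classes on abelian varieties are absolutely Hodge \cite{De}.

\subsection{Block spaces}
We view the Siegel space $\Dfr$ as the set of positive Lagrangian subspaces $F\subset\Cbb^{2g}$. Let $\Jcal\subset\Dfr$ consist of the subspaces $H^{1,0}(X)$, for all smooth curves $X$ and all symplectic bases of $H^1(X,\Z)$.

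Fix $F\in\Dfr$. Let $\Sym(F)$ be the space of linear maps $Z:F\to\ol F$ whose matrix in an orthonormal basis and its conjugate is symmetric. Taking graphs identifies $\{Z\in\Sym(F):\|Z\|<1\}$ with $\Dfr$. At the point $Z$, the vector $v+Zv$ has squared Hodge norm $\|v\|^2-\|Zv\|^2$. The unitary group $\mathrm U(F)$ acts on $\Sym(F)$ by $Z\mapsto\bar kZk^{-1}$.

\begin{definition}
The \emph{block space} of an orthogonal decomposition $F=F_1\oplus F_2\oplus F_3$ is
\[
\q=\{Z\in\Sym(F): ZF_1\subset\ol F_2,\ ZF_2\subset\ol F_1,\ ZF_3\subset\ol F_3\}.
\]
Its \emph{weight} is $2\dim F_2+\dim F_3$.
\end{definition}

Call a pair $(\alpha,F)\in\Mat_{2g}(\R)\times\Dfr$ \emph{of type $r$} if
\[
\alpha F\subset F,\qquad \alpha\alpha^*=\alpha^*\alpha,\qquad \sum_{a\in\Cbb}\min(m_a,m_{\bar a})=r,
\]
where $m_a$ is the multiplicity of the eigenvalue $a$ on $F$. If $\alpha$ generates the centre of $\End(J)\otimes\Q$, then $(\alpha,H^{1,0}(X))$ is of type $r(X)$.

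\begin{lemma}\label{type}
If $(\alpha,F)$ is of type $r$, then the $Z\in\Sym(F)$ with $\alpha$-stable graph lie in one block space of weight $r$.
\end{lemma}

\begin{proof}
Such a $Z$ commutes with $\alpha$. So it maps the $a$-eigenspace of $F$ into the conjugate of the $\bar a$-eigenspace. Put the real eigenspaces in $F_3$. From each pair of non-real conjugate eigenvalues, put a smaller eigenspace in $F_2$ and the other in $F_1$.
\end{proof}

\subsection{Enlarging a block space}
A \emph{triple system} is a linear subspace $\p\subset\Sym(F)$ closed under the matrix operation $\{X,Y,Z\}=X\bar YZ+Z\bar YX$. The next lemma is the only place where the rank of the Hodge group is used.

\begin{lemma}\label{enlarge}
Let $\p$ be a triple system stable under a torus of dimension $g-\delta$ in $\mathrm U(F)$. Let $\q$ be a block space of weight $r$. Then there is a block space $\q'$ of weight at most $r+\max\{2,4\delta\}$ such that
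\[
\p\subset\q'\qquad\text{or}\qquad\dim(\p\cap\q')>\dim(\p\cap\q).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the shape of $\p$.} We show that there are decompositions
\[
F=U_0\oplus U_1\oplus\dots\oplus U_k\ \text{(orthogonal)},\qquad \p=\bigoplus\p_s,\qquad \p_s\subset\Sym(U_s),
\]
with $\dim U_0\le4\delta$, such that for each $s\ge1$ one of the following holds:
\begin{itemize}
\item[(a)] $\p_s=\Sym(U_s)$;
\item[(b)] $U_s=P\oplus Q$ orthogonally, and $\p_s=\{Z\in\Sym(U_s):ZP\subset\ol Q,\ ZQ\subset\ol P\}$.
\end{itemize}

Let $T$ be a maximal torus of the stabilizer of $\p$ in $\mathrm U(F)$. Choose an orthonormal eigenbasis $e_1,\dots,e_g$, with characters $\chi_i$. The linear relations among the $\chi_i$ form a lattice of rank at most $\delta$. Hence at most $4\delta$ indices occur with nonzero coefficient in some relation of the form $\chi_i+\chi_j-\chi_k-\chi_l=0$. Call these indices exceptional.

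The space $\p$ is spanned by weight vectors. For a weight vector $X\in\p$, the group $\exp(\sqrt{-1}\,tX^*X)$ commutes with $T$. It preserves $\p$, since it acts infinitesimally by a multiple of $Z\mapsto\{X,X,Z\}$. So it lies in $T$, and $X^*X$ is diagonal. Write $E_{ij}$ for the symmetric matrix with ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. Diagonality of $X^*X$ gives:
\begin{itemize}
\item[$(*)$] a weight vector $X\in\p$ supported on the $i$-th row and column, with $X_{ii}=0$, is a multiple of some $E_{ij}$.
\end{itemize}

Call $i$ \emph{good} if every weight vector in $\p$ with nonzero $i$-th row is a multiple of some $E_{ij}$. A non-exceptional index $i$ is good. Indeed, if a weight vector has $X_{ij}\ne0$ and $X_{kl}\neq0$, then $i$ occurs equally often in $(i,j)$ and in $(k,l)$. So $X$ is a multiple of $E_{ii}$, or $(*)$ applies.

If $i$ is good and $E_{ij}\in\p$ with $j\ne i$, then $j$ is good. To see this, let $Y\in\p$ be a weight vector with nonzero $j$-th row. We may assume that its $i$-th row is zero. By the above, $Y$ is an eigenvector of $Z\mapsto\{E_{ij},E_{ij},Z\}$. This operator multiplies the entry $(k,l)$ by the number of terms of $(k,l)$ lying in $\{i,j\}$. So $Y$ is a multiple of $E_{jj}$, or $(*)$ applies to it.

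Let $U_0$ be spanned by the $e_i$ with $i$ not good. On the good indices form a graph, with loops allowed, by joining $i$ and $j$ when $E_{ij}\in\p$. Then $\p$ is the sum of $\p\cap\Sym(U_0)$ and the lines given by the edges. For a walk $i,j,k,l$, the weight vector $\{E_{ij},E_{jk},E_{kl}\}$ has nonzero entry $(i,l)$, so $i$ and $l$ are joined. Thus the ends of every walk of odd length are joined. Each connected component is therefore either complete with all loops or complete bipartite. These are the cases (a) and (b).

\emph{Step 2: adapting $\q$.} Consider the algebra of operators on $F\oplus\ol F$ generated by the projections to $F$ and $\ol F$, the elements of $\p\cap\q$ (extended by zero on $\ol F$), and their adjoints. It is stable under adjoints and complex conjugation, so it is semisimple with orthogonal isotypic components. Let $N_1,N_2,N_3$ be the sums of the irreducible submodules $N$ for which $\dim(N\cap F)-\dim(N\cap\ol F)$ is positive, negative and zero respectively. Put $F_i=F\cap N_i$. Then
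\[
N_1=F_1\oplus\ol F_2,\qquad N_2=F_2\oplus\ol F_1,\qquad N_3=F_3\oplus\ol F_3,
\]
so the resulting block space contains $\p\cap\q$. Its weight is the sum of the numbers $\min(\dim N\cap F,\dim N\cap\ol F)$ over the irreducible constituents. This is at most $r$, because the three analogous subspaces attached to $\q$ are submodules.

We may therefore replace $\q$ by this block space. Each $U_s\oplus\ol U_s$ is a submodule, and so are $P\oplus\ol Q$ and $Q\oplus\ol P$ in case (b). Hence $U_s$, $P$ and $Q$ are the sums of their intersections with the $F_i$, and $\dim(P\cap F_3)=\dim(Q\cap F_3)$. In particular $\p\cap\q=\bigoplus(\p_s\cap\q)$.

\emph{Step 3: changing one summand.} If $\p\subset\q$ we are done. Otherwise choose $s$ with $\p_s\not\subset\q$, and change the decomposition inside $U_s$ only. If $s=0$, move all of $U_0$ to $F_3$. The weight grows by at most $4\delta$.

In case (a), put $u_i=\dim(U_s\cap F_i)$, so that $\dim(\p_s\cap\q)=u_1u_2+\binom{u_3+1}{2}$. If $u_1\ge u_2+2$, move a line from $F_1$ to $F_2$. This raises the dimension, and raises the weight by $2$. If $u_1\le u_2+1$, move all of $U_s$ to $F_3$, which raises the weight by at most $1$.

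In case (b), assume $p=\dim P\ge q=\dim Q$. Put $p_i=\dim(P\cap F_i)$ and $q_i=\dim(Q\cap F_i)$. The summand contributes $2j$ to the weight, where $j=p_2+q_2+q_3$. The dimension of $\p_s\cap\q$ is $p_1q_2+p_2q_1+p_3q_3$, which is at most $pj$ and less than $pq$. Put a subspace of $Q$ of dimension $\min(j+1,q)$ in $F_2$, and its orthogonal complement in $U_s$ in $F_1$. The dimension becomes $p\min(j+1,q)$, and the weight grows by at most $2$.
\end{proof}

\section{Exclusion of analytic arcs of Jacobians}

\subsection{Set-ups}\label{setup}
Choose a normal flat projective $\Z$-scheme $\ol M$ with a finite surjective morphism to the stack of stable curves of genus $g$. Let $\partial$ be the pull-back of the boundary divisor, with canonical section $t$, and let $M=\ol M\setminus\partial$. Let $E$ be the Hodge bundle and $\lambda=\det E$. Over $\Q$ the bundle $\lambda$ is semiample, and the morphism it defines is quasi-finite on $M$ by Torelli's theorem.

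The Hodge metric has logarithmic singularities \cite[V.4]{FC}, \cite{Sch}. That is, fix continuous metrics over $\ol M(\Cbb)$, with $\|t\|\le1/3$. Then the Hodge norm on $E$ differs from the continuous one, in both directions, by a factor at most
\begin{equation}\label{log}
C\,(\log\|t\|^{-1})^{\kappa}.
\end{equation}

Fix integers $c_2,c_3\ge0$ such that $r=2c_2+c_3$ satisfies $6r<g-1$. Let $G\to\ol M$ parametrize pairs of subbundles $\Scal_2,\Scal_3\subset E$ of ranks $c_2,c_3$. The line bundle
\[
\nu=\lambda-2\det\Scal_2-\det\Scal_3
\]
on $G$ is relatively ample over $\ol M$.

\begin{lemma}\label{big}
Let $Y\subset G_\Cbb$ be an irreducible closed subvariety not contained in $\partial$. Then $a\nu-b\lambda$ is big on $Y$ for some integers $a,b>0$.
\end{lemma}

\begin{proof}
Let $B\to Y$ be a map from a smooth projective curve, with image not contained in $\partial$. Let $f:S\to B$ be the corresponding relatively minimal semistable fibration, and $\mu$ the maximal slope of $f_*\omega_{S/B}$. Xiao's inequality \cite{Xi} and Noether's formula give
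\[
(2g-2)\mu\le\omega_{S/B}^2\le12\deg_B\lambda.
\]
(The first holds because $\omega_{S/B}$ is nef and $\omega_{S/B}-\mu\cdot(\text{fibre})$ is pseudo-effective.) Put $b=g-1-6r>0$. Since $\deg_B\Scal_i\le c_i\mu$, the bundle
\[
\eta=(g-1)\nu-b\lambda=6r\lambda-(g-1)(2\det\Scal_2+\det\Scal_3)
\]
has nonnegative degree on $B$. A line bundle on a projective manifold with nonnegative degree on all covering families of curves is pseudo-effective \cite[Theorem 0.2]{BDPP}. So $\eta$ is pseudo-effective on a resolution of $Y$.

The bundle $\lambda$ is big on the image of $Y$ in $\ol M_\Cbb$, and $\nu$ is relatively ample. Hence $\nu+m\lambda$ is big on $Y$ for some $m>0$. So is
\[
(m+1)\eta+b(\nu+m\lambda)=\big((m+1)(g-1)+b\big)\nu-b\lambda.\qedhere
\]
\end{proof}

\subsection{The case of a fixed block space}

\begin{proposition}\label{leaf}
Let $F\in\Dfr$, and let $\q\subset\Sym(F)$ be a block space of weight $r$ with $6r<g-1$. Then $\Jcal\cap\q$ is countable.
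\end{proposition}

No rationality is required of $\q$.

\begin{proof}
Let $\widetilde M\to M(\Cbb)$ be the covering given by the symplectic bases of $H^1(X,\Z)$. The period map $\widetilde M\to\Dfr$ has image $\Jcal$ and discrete fibres, and $\widetilde M\to M(\Cbb)\times\Dfr$ is proper. If the claim fails, the preimage of $\q$ has an irreducible component $\Lcal$ of positive dimension.

Take $c_i=\dim F_i$. The graphs of $Z|_{F_2}$ and $Z|_{F_3}$ define a holomorphic map $\Lcal\to G(\Cbb)$. Let $Y$ be the Zariski closure of its image. By Lemma~\ref{big}, after multiplying $a$ and $b$ by a positive integer, there is a nonzero section $s$ of $a\nu-b\lambda$ on $Y$ which is divisible by $t$. By \eqref{log}, its Hodge norm $\|s\|$ extends continuously by zero to $Y\cap\partial$.

For $Z\in\q$ the operator $Z^*Z$ preserves each $F_i$. Put $d_i=\det(1-Z^*Z|_{F_i})$ and $d=d_1d_2d_3$. The blocks $Z|_{F_1}$ and $Z|_{F_2}$ are transposes of each other, so $d_1=d_2$. Applying $1+Z$ to orthonormal bases gives holomorphic frames of $\lambda$, $\det\Scal_2$ and $\det\Scal_3$ on $\Lcal$, with squared norms $d$, $d_2$ and $d_3$. The induced frame of $\nu$ has norm one. In these frames $s$ becomes a nonzero holomorphic function $\sigma$ on $\Lcal$, and
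\[
|\sigma|^2=\|s\|^2\,d^{\,b}.
\]

Both factors are bounded above. So on a set $\{|\sigma|\ge\epsilon\}$ with $\epsilon>0$, both are bounded away from zero. The first bound confines this set to a compact part of $M(\Cbb)$, and the second to a compact part of $\Dfr$. Thus the set is compact. By the maximum principle $\sigma$ is constant, so $\Lcal$ is compact. It then maps to a point of the bounded domain $\Dfr$, which contradicts the discreteness of the fibres.
\end{proof}

\subsection{The case of a moving endomorphism}
We use the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT} in the following form. Let $\pi:\Dfr'\to S'$ uniformize a connected Shimura variety. Let $R\subset\Dfr'$ and $V\subset S'$ be algebraic subvarieties. Let $U$ be an irreducible component of $R\cap\pi^{-1}V$ whose image lies in no proper weakly special subvariety. Then $\dim R+\dim V\ge\dim S'+\dim U$.

\begin{proposition}\label{arc}
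Let $(\alpha(u),F(u))_{0\le u\le1}$ be a continuous path of pairs of type $r$, real analytic on $(0,1)$. Assume that $\alpha$ is semialgebraic and that $F$ is a nonconstant path in $\Jcal$. If the Hodge group of $F(0)$ has rank $g-\delta$, then
\[
6\big(r+\max\{2,4\delta\}\big)\ge g-1.
\]
\end{proposition}

\begin{proof}
Choose a weakly special subdomain $\Dfr'\subset\Dfr$ of least dimension containing the path $F$. Thus $\Dfr'=\mathbf H(\R)^+F(0)$, where $\mathbf H$ is a semisimple $\Q$-group normalized by the Hodge group of $F(0)$. Use coordinates centred at $F(0)$, and write $Z(u)$ for $F(u)$. By the compatibility of Harish-Chandra embeddings \cite[Chapter II]{Sa},
\[
\Dfr'=\p\cap\Dfr,\qquad\text{where }\p=\mathrm{Lie}(\mathbf H)_\Cbb\cap\Sym(F(0)).
\]
Since $[[\p,\bar\p],\p]\subset\p$, this is a triple system. A maximal real torus of the Hodge group containing the Hodge circle lies in $\mathrm U(F(0))$, has dimension $g-\delta$, and preserves $\p$.

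Let $S'$ be the quotient of $\Dfr'$ by a neat arithmetic subgroup of $\mathbf H(\Q)\cap\mathrm{Sp}_{2g}(\Z)$ preserving it. Let $V\subset S'$ be the Zariski closure of the image of the path. It is irreducible by analyticity, and $\dim V\ge1$. It lies in no proper weakly special subvariety of $S'$. Indeed, the preimage of such a subvariety is a countable union of smaller weakly special subdomains, and one of them would contain the whole path.

Let $I\subset\Mat_{2g}(\Cbb)\times\p$ be the Zariski closure of the path $(\alpha(u),Z(u))$, which is also irreducible. Apply Ax--Schanuel to the Zariski closure of the path $Z$ in $\p$, with a component $U$ containing this path. We get
\[
\dim I+\dim V\ge\dim\p+1.
\]
As $\alpha$ is semialgebraic, the image of $I$ in $\Mat_{2g}(\Cbb)$ has dimension at most one. So the fibre of $I$ over $\alpha(0)$ has dimension at least $\dim\p-\dim V$. Every $Z$ in this fibre has an $\alpha(0)$-stable graph. Lemma~\ref{type} gives a block space $\q$ of weight $r$ with $\dim(\p\cap\q)\ge\dim\p-\dim V$.

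Take $\q'$ as in Lemma~\ref{enlarge}. In both of its alternatives,
\[
\dim(\p\cap\q')+\dim V>\dim\p.
\]
The preimage of $V$ in $\Dfr'$ has dimension $\dim V$ at $0$. So it meets $\q'$ in an analytic germ of positive dimension at $0$. This germ lies in $\Jcal$, because $V$ maps into the closure of $\Tcal_g^\circ$, the locus $\Tcal_g^\circ$ is open in its closure, and $F(0)\in\Jcal$. By Proposition~\ref{leaf}, the weight of $\q'$ is at least $(g-1)/6$.
\end{proof}

\section{Heights and Galois orbits}

\subsection{Arithmetic estimates}
Fix $\Qbar\subset\Cbb$. For a curve or a CM abelian variety over $\Qbar$, choose a semistable model over the integers of a large number field. Its first logarithmic de Rham cohomology is a lattice in $H^1_{\rm dR}$. A polarization provides Hodge metrics at all complex embeddings. Subspaces carry the saturated lattice and the induced metrics, and $\adeg$ is the Arakelov degree divided by the degree of the field. For a curve the lattice $H$ sits in an exact sequence
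\begin{equation}\label{hodge}
0\to E\to H\to E^\vee\to0,
\end{equation}
compatible with the metrics up to a universal constant.

We need the following known results. All abelian varieties in them have dimension at most $g$.

\begin{itemize}
\item[(A)] \cite{MW,GR} If $A$ is principally polarized over a number field of degree $D$, then $\End(A_{\Qbar})$ has a $\Z$-basis whose elements satisfy $\tr(uu^\dagger)\le C\max(D,h_F(A))^\kappa$.

\item[(B)] (The matrix lemma, see \cite{Au}.) For such an $A$, a period matrix of any conjugate lying in Siegel's fundamental domain $\mathfrak F$ has entries of size at most $CD\max(1,h_F(A))$.

\item[(C)] \cite[\S3]{Ts}, based on \cite{AGHM,YZ}. If $B$ has CM by the maximal order of a CM field $L$ of degree $2\dim B$, then $h_F(B)\le C_\varepsilon|\disc L|^\varepsilon$.

\item[(D)] If such a $B$ has a polarization of degree $d$, then every line in $H^1_{\rm dR}(B)$ has degree at most $C(\max(1,h_F(B))+\log d)$. For subspaces of $H^0(B,\Omega^1)$ this is Bost's slope estimate, see \cite{Ga}. The degree of $H^0(B,\Omega^1)$ is $h_F(B)+\frac14\log d+O(1)$, which is bounded below. So the estimate passes to the dual, and by the polarization to the quotient $H^1(B,\mathcal O)$.

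\item[(E)] Let $X$ be a curve and $B_1,\dots,B_n$ polarized CM abelian varieties over $\Qbar$. Let
\[
\psi:H^1(X,\Z)^{\otimes n}\to\textstyle\bigotimes_iH^1(B_i,\Z)
\]
be a morphism of Hodge structures. Then its de Rham realization is defined over $\Qbar$, preserves the lattices, and has the same Hilbert--Schmidt norm at every complex embedding.
\end{itemize}

Statement (E) combines three theorems. By \cite{De}, $\psi$ is absolutely Hodge, so its squared norm at every embedding is the rational number $\tr(\psi^\dagger\psi)$. By \cite{Bl}, its de Rham and $p$-adic realizations correspond under the $p$-adic comparison isomorphism. Finally, our models have torsion-free logarithmic de Rham cohomology. So by \cite[Theorem 8.7]{CK}, the de Rham lattice over $\mathcal O_{\Cbb_p}$ is the de Rham specialization of the Breuil--Kisin--Fargues module attached to the \'etale lattice. That construction is functorial and commutes with tensor products.

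\subsection{The height bound}\label{sec-height}

\begin{proof}[Proof of Theorem \ref{height}]
For each integer matrix $\alpha$ and each $r<(g-1)/6$, only countably many $F\in\Jcal$ make $(\alpha,F)$ a pair of type $r$. This follows from Lemma~\ref{type} and Proposition~\ref{leaf}. So the curves with $6r(X)<g-1$ form a countable set. This set is stable under $\mathrm{Aut}(\Cbb)$, so its members are defined over $\Qbar$.

Let $X$ be such a curve, and choose $x\in M(\Qbar)$ above it. Let $D$ now be the degree of $x$; it is at most $C$ times the degree of any field of definition of $X$. Write $E_\chi\subset H_\chi$ for the eigenspaces of the centre of $\End(J)\otimes\Q$ on $E$ and $H$. From each pair $\{\chi,\bar\chi\}$ of non-real characters choose $\chi$ with $m_\chi\ge m_{\bar\chi}$, and call the set of these choices $\Xi$. The subspaces
\[
\Scal_2=\bigoplus_{\chi\in\Xi}E_{\bar\chi},\qquad\Scal_3=\bigoplus_{\chi=\bar\chi}E_\chi
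\]
define a point $y\in G(\Qbar)$, for one of the finitely many schemes $G$ of \S\ref{setup}. Let $h\ge2$ be a height on $G$ for an ample line bundle. Put
\[
\Phi=\max(D,h(y)).
\]

\emph{Step 1: reduction to Arakelov degrees.} Let $Y$ be as in Lemma~\ref{big} and defined over $\Qbar$. By bigness, on a dense open subset of $Y$ the height $h$ is bounded by a constant times $\max(1,ah_\nu-bh_\lambda)$. Moreover $h_\lambda$ is bounded below. Noetherian induction gives $h\le C\max(1,h_\nu)$ on $(G\setminus\partial)(\Qbar)$.

The section $t$ is integral, so the average of $\log\|t\|^{-1}$ over the conjugates of $y$ is at most $Ch(y)$. By \eqref{log} and the concavity of the logarithm, passing from continuous metrics to Hodge metrics changes degrees at $y$ by $O(\log\Phi)$. Hence $h_F(J)\le C h(y)$, and
\begin{equation}\label{step1}
h(y)\le C\max\big(0,\ \adeg E-2\,\adeg\Scal_2-\adeg\Scal_3\big)+C\log\Phi.
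\end{equation}

\emph{Step 2: a small central endomorphism.} For each conjugate of $X$, choose a symplectic basis with period point in $\mathfrak F$. By (B), the Hodge norm is within a factor $\Phi^\kappa$ of the Euclidean norm in this basis. By (A), $\End(J)$ has a basis of integer matrices with entries at most $\Phi^\kappa$.

The centre is cut out by linear equations, and its generators form the complement of a hypersurface of bounded degree. So the centre of $\End(J)\otimes\Q$ has a generator $\alpha\in\End(J)$ with entries at most $\Phi^\kappa$. Its eigenvalues obey a bound of the same kind, and it is normal for the Hodge metric at every embedding. Therefore
\begin{equation}\label{alpha}
\text{on every conjugate of $X$, the matrix of $\alpha$ has entries at most $\Phi^\kappa$.}
\end{equation}

The eigenprojectors of $\alpha$ are orthogonal. They preserve the lattices after multiplication by the discriminant of the minimal polynomial of $\alpha$, an integer of size at most $\Phi^\kappa$. So, up to $O(\log\Phi)$, degrees are additive over eigenspaces, also within the sequence \eqref{hodge}. The $\chi$-part of $E^\vee$ is dual to $E_{\bar\chi}$. Thus
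\begin{equation}\label{step2}
\begin{aligned}
\adeg E-2\,\adeg\Scal_2-\adeg\Scal_3
&=\sum_{\chi\in\Xi}\big(\adeg E_\chi-\adeg E_{\bar\chi}\big)+O(\log\Phi)\\
&=\sum_{\chi\in\Xi}\adeg H_\chi+O(\log\Phi).
\end{aligned}
\end{equation}

\emph{Step 3: comparison with CM abelian varieties.} Fix $\chi\in\Xi$. It is an embedding of a CM field $L$, which is a factor of the centre. This field is generated by the image of $\alpha$, so $|\disc L|\le\Phi^\kappa$. Let $N$ be the corresponding summand of $H^1(X,\Q)$, and $n=\dim_LN$. For each embedding $\sigma$ of $L$ we have $m_\sigma+m_{\bar\sigma}=n$. So there are CM types $\Theta_1,\dots,\Theta_n$ of $L$ such that each $\sigma$ lies in exactly $m_\sigma$ of them.

Put $B_i=\Cbb^{\Theta_i}/\mathcal O_L$. The ring $\mathcal O_L$ has a basis whose conjugates are at most $\Phi^\kappa$ in size. We polarize $B_i$ by $\tr_{L/\Q}(\xi_iv\bar w)$, where $\xi_i\in\mathcal O_L$ is purely imaginary, has the required signs, and has conjugates at most $\Phi^\kappa$. The polarization has degree at most $\Phi^\kappa$. The Hodge norm is within a factor $\Phi^\kappa$ of the Euclidean norm in that basis.

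The Hodge structures $\bigwedge_L^nN$ and $\bigotimes_LH^1(B_i,\Q)$ have dimension one over $L$. Both have type $(m_\sigma,m_{\bar\sigma})$ at $\sigma$, so any $L$-linear isomorphism between them respects the Hodge structures. We obtain
\[
\psi:H^1(X,\Q)^{\otimes n}\twoheadrightarrow{\textstyle\bigwedge}^n_LN\simeq{\textstyle\bigotimes}_LH^1(B_i,\Q)\hookrightarrow{\textstyle\bigotimes}_\Q H^1(B_i,\Q),
\]
where the last map comes from the direct factor $L$ of the algebra $L^{\otimes n}$.

To fix the isomorphism, take an $L$-basis of $N$ among the projections of the basis vectors of $H^1(X,\Z)$, and identify $H^1(B_i,\Q)$ with $L$ by the trace. The matrix of $\psi$ is then computed by a bounded number of arithmetic operations from the entries of $\alpha$ and the coordinates of our basis of $\mathcal O_L$ in powers of $\alpha$. All these are rational numbers of multiplicative height at most $\Phi^\kappa$. After clearing denominators, $\psi$ is integral and has Hodge norm at most $\Phi^\kappa$.

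By (E), its de Rham realization is integral and has norm at most $\Phi^\kappa$ at every embedding. It is alternating, and it maps $\det H_\chi$ injectively into $\ell_1\otimes\dots\otimes\ell_n$, where $\ell_i$ is the $\chi$-eigenline of $H^1_{\rm dR}(B_i)$. By (C) and (D),
\[
\adeg H_\chi\le\sum_i\adeg\ell_i+C\log\Phi\le C_\varepsilon\Phi^\varepsilon.
\]

Together with \eqref{step1} and \eqref{step2}, this gives $h(y)\le C_\varepsilon\max(D,h(y))^\varepsilon$. Taking $\varepsilon=1/2$ yields
\begin{equation}\label{orbit}
\Phi\le CD.
\end{equation}
Hence $h_F(J)\le Ch(y)\le C_\varepsilon D^\varepsilon$.
\end{proof}

\subsection{End of the proof}
We use the following form of the Pila--Wilkie theorem \cite[Corollary 7.2]{HP}. Let $\mathcal Z\subset\R^m\times\R^n$ be definable in $\R_{\rm an,exp}$, and let $\varepsilon>0$. Then there is $c>0$ with the following property. Suppose that the points of a set $\Sigma\subset\mathcal Z$ have rational first coordinates of height at most $T$, and have more than $cT^\varepsilon$ distinct second coordinates. Then there is a continuous definable path in $\mathcal Z$ whose first component is semialgebraic, and whose second component is nonconstant and starts at the second coordinate of a point of $\Sigma$.

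\begin{proof}[Proof of Theorem \ref{main}]
Suppose that infinitely many curves satisfy \eqref{hyp}. We may assume that they share the same $r$ and $\delta$. The constructions of \S\ref{sec-height} apply to them. By \eqref{orbit} and Northcott's theorem, their degrees $D$ are unbounded.

The uniformization of $\Acal_g$ is definable on $\mathfrak F$ \cite{PS}. Hence so is the set
\[
\mathcal Z=\{(\alpha,F)\text{ of type }r:\ F\in\Jcal\cap\mathfrak F\}.
\]
Since $M$ is finite over the moduli space, each of our curves has at least $D/C$ pairwise non-isomorphic Galois conjugates. They all have the same $r$ and $\delta$. By Torelli's theorem they give points of $\mathcal Z$ with distinct second coordinates. By \eqref{alpha} and \eqref{orbit}, the first coordinates are integer matrices of height at most $(CD)^\kappa$.

Take $\varepsilon=1/(2\kappa)$ and $D$ large. We obtain a path $(\alpha(u),F(u))$ in $\mathcal Z$, with $\alpha$ semialgebraic and $F$ nonconstant, such that $F(0)$ is the period point of one of these conjugates. By analytic cell decomposition the path is piecewise real analytic. Restrict it to the first piece on which $F$ is nonconstant; this does not change the initial point of $F$. Proposition~\ref{arc} now contradicts \eqref{hyp}.
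\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We check \eqref{hyp} in each case. CM factors contribute nothing to $r$, and $\Hg(J)$ surjects onto the Hodge group of every isogeny factor.

(i) If the elliptic curve has CM, then $r=0$ and $\delta\le1$. Otherwise $r=1$, and $\Hg(J)$ surjects onto $\mathrm{SL}_2$ and onto a torus of dimension $g-1$, so $\delta=0$. In both cases the left side of \eqref{hyp} is at most $4$.

(ii) Here $r\le c$ and $\delta\le c$.

(iii) The special unitary group has rank $g-e$, so $\delta\le e$. Applying \eqref{rmin} to the eigenspaces of $L$ gives $r\le2\sum_i\min(p_i,q_i)$.

(iv) A connected reductive subgroup of $\mathrm{Sp}_{2g}(\Cbb)$ of rank $g$ is a product of general linear and symplectic groups in their standard representations. Since $\Hg(J)_\R$ has a compact maximal torus, it is a product of groups $\mathrm U(p,q)$ and $\mathrm{Sp}_{2m}(\R)$. These contribute $2\min(p,q)$ and $m$ to $r$. So $r$ is at most twice the real rank, while $\delta=0$.
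\end{proof}

\begin{remark}
Removing $\delta$ from \eqref{hyp} would give Conjecture~\ref{conj} for all $g\ge14$. It would also exclude families of Jacobians in which an isogeny factor of small codimension runs through a Shimura curve. We do not know how to exclude these in general.
\end{remark}

\end{document}
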